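\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\name}{\mathsf{name}}
\newcommand{\secr}{\mathsf{sec}}
\newcommand{\tg}{\mathsf{tag}}
\newcommand{\inv}{\mathsf{inv}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\opn}{\mathsf{open}}
\newcommand{\step}{\mathsf{step}}
\newcommand{\Next}{\mathsf{Next}}
\newcommand{\Val}{\mathsf{Val}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\HGen}{\mathsf{HGen}}
\newcommand{\StatGen}{\mathsf{StatGen}}
\newcommand{\iO}{\mathsf{iO}}
\newcommand{\hk}{\mathit{hk}}
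\newcommand{\bits}{\{0,1\}}

\begin{document}

\title{Adaptive attacks and tight black-box lower bounds for Yao's garbled circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that CPA security of the underlying encryption scheme does not imply adaptive security of Yao's
garbled circuits. Assuming indistinguishability obfuscation and LWE, we construct a CPA-secure secret-key scheme with
public parameters for which an efficient adaptive adversary recovers the hidden part of the input. Without any
assumption, we show that black-box reductions for circuits of depth $\delta$ must lose a factor
$2^{\delta-O(\log\delta)}$. This matches the known upper bound $2^{O(\delta)}$ up to the constant in the exponent and
improves the previous lower bound $2^{\Omega(\sqrt{\delta})}$. The same method breaks the adaptive security of Yao's
secret sharing scheme.
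\end{abstract}

\section{Introduction}\label{intro}

Whether Yao's garbled circuits \cite{yao} remain secure when the input is chosen after the garbled circuit has been
seen is a basic question about one of the oldest constructions in secure computation. Lindell and Pinkas \cite{lp}
proved that any CPA-secure encryption scheme gives \textit{selective} security, where the input is fixed in advance.
Bellare, Hoang and Rogaway \cite{bhr} observed that applications such as one-time programs and secure outsourcing need
\textit{adaptive} security. Applebaum, Ishai, Kushilevitz and Waters \cite{aikw} showed that adaptive simulation is
impossible for circuits with long outputs if the table that decodes the output is published with the garbled circuit.
Their argument does not apply to indistinguishability, or to the variant in which this table is sent with the input.
Jafargholi and Wichs \cite{jw}, building on \cite{hjosw}, proved that this variant is adaptively secure for circuits
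of logarithmic depth. Kamath, Klein and Pietrzak \cite{kkp} proved adaptive indistinguishability for circuits of small
treewidth.

For general circuits, the known negative results concern methods of proof. Kamath, Klein, Pietrzak and Wichs
\cite{kkpw} showed that black-box reductions must lose a factor which is subexponential in the depth, and Acharya,
Azari and Kamath \cite{aak} proved limitations for the free-XOR variants. This leaves two questions. Is Yao's
construction adaptively secure for every CPA-secure scheme, by some argument which is not black-box? And can a better
reduction go beyond logarithmic depth for all circuits?

We answer both questions negatively, the first under standard assumptions and the second unconditionally. Our
counterexample has public parameters, which are generated honestly and shared by all keys. The security proofs above
use encryption as a black box, so they apply to such schemes without change. In particular, Yao's construction with
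our scheme is selectively secure.

\subsection{Definitions}\label{definitions}

We first fix the versions of encryption, garbling and security to which our theorems refer.

\begin{definition}
An encryption scheme consists of a setup algorithm, whose output is given to all other algorithms and to all
adversaries, a key sampler, and algorithms $\Enc$ and $\Dec$ with $\Dec_r(\Enc_r(M))=M$ for every key $r$.
\begin{enumerate}
\item As Yao's construction requires, decrypting with an independently sampled key must give $\bot$ except with
negligible probability.
\item In the CPA game, a key $r$ and a bit $b$ are sampled. The adversary repeatedly submits messages $M_0,M_1$ of
equal length and receives $\Enc_r(M_b)$. Its advantage is the probability that it guesses $b$, minus $\frac12$.
\item The scheme is CPA-secure if every efficient adversary has at most negligible advantage.
\end{enumerate}
\end{definition}

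\begin{definition}
Let $C$ be a Boolean circuit of fan-in two. We identify each gate with its output wire. Yao's garbling samples
independent keys $r_w^0,r_w^1$ for each wire $w$.
\begin{enumerate}
\item If $w$ applies the operation $g$ to a left input $u$ and a right input $v$, its table $\tau_w$ consists of the
four ciphertexts $\Enc_{r_u^b}(\Enc_{r_v^c}(r_w^{g(b,c)}))$, for $b,c\in\bits$, in random order.
\item The garbled circuit is the list of all tables.
\item The garbled input for $x$ consists of the key $r_j^{x_j}$ for each input wire $j$, together with the map from
output keys to output values.
\end{enumerate}
\end{definition}

\begin{definition}\label{adaptivegame}
In the adaptive game on $C$, the adversary receives the garbled circuit and then chooses two inputs on which $C$ has
the same value. It receives the garbled input for one of them, chosen at random, and wins if it guesses which one.
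\end{definition}

\begin{remark}
Adaptive simulation security and adaptive indistinguishability both imply that this game cannot be won with
probability noticeably above $\frac12$, so an attack on it refutes both. Our attack never uses the output map, so it
does not matter when that map is sent.
\end{remark}

\begin{definition}\label{blackbox}
Fix a security parameter and a circuit $C$. A $(q,\eta)$ black-box reduction is an oracle algorithm with the following
property. Take any encryption scheme and any adversary, efficient or not, which wins the adaptive game on $C$ with
probability at least $\frac{9}{10}$. Given oracle access to the scheme and to the adversary's next-message function,
the reduction has CPA advantage at least $\eta$. It makes at most $q$ queries in total to these oracles and to the CPA
challenger. Its loss is $q/\eta$.
\end{definition}

Access to the next-message function allows the reduction to rewind the adversary.

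\subsection{Notation and conventions}

The security parameter is $\lambda$. Efficient adversaries are non-uniform and have size polynomial in $\lambda$, and
all assumptions are made against such adversaries only. LWE is the learning with errors assumption with polynomial
modulus. Circuits may have any fan-out. Procedures return $\bot$ on malformed arguments, including $\bot$ itself, and
to reject means to return $\bot$. We write $[n]=\{1,\dots,n\}$.

\subsection{Technical comparison with previous work}

The best previous bounds in terms of depth are as follows.

\begin{theorem}[\cite{jw}, \cite{kkpw}]
Every circuit $C$ of depth $\delta$ has a black-box reduction with loss $2^{O(\delta)}\mathrm{poly}(|C|)$. There are
circuits of depth $\delta$ for which every black-box reduction has loss $2^{\Omega(\sqrt{\delta})}$.
\end{theorem}

Our results use explicit circuits $C_\ell$ with one output bit, size $O(\ell^2)$ and depth $\ell+O(\log\ell)$, which
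are defined in Subsection \ref{garblingattack}.

\begin{theorem}\label{main}
Assume LWE and indistinguishability obfuscation for circuits. For every constant $\varepsilon>0$ there is a CPA-secure
encryption scheme for which an efficient adversary wins the adaptive game on $C_{\lceil\lambda^\varepsilon\rceil}$
with all but negligible probability.
\end{theorem}

\begin{theorem}\label{tight}
For all sufficiently large $\ell$ and all $\lambda\geq2\ell$, every black-box reduction for $C_\ell$ has loss
$\Omega(2^\ell)$. In terms of the depth $\delta$ of $C_\ell$, the loss is at least $2^{\delta-O(\log\delta)}$.
\end{theorem}

Thus black-box reductions with polynomial loss exist for all polynomial-size circuits of depth $\delta$ if and only if
$\delta=O(\log\lambda)$. The bound of \cite{kkpw} excluded them only for $\delta=\omega(\log^2\lambda)$.

Yao also gave a secret sharing scheme for monotone circuits, which was written up in \cite{vinod}. Jafargholi et al.\
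\cite{jkkkpw} proved it adaptively secure with a loss exponential in the depth. For deep circuits it can be broken in
the same way.

\begin{theorem}\label{sharing}
Under the assumptions of Theorem \ref{main}, for every constant $\varepsilon>0$ there are a CPA-secure encryption
scheme and monotone circuits of polynomial size and depth $O(\lambda^\varepsilon)$ for which Yao's secret sharing
scheme is adaptively insecure. An efficient adversary corrupts an unauthorized set of parties and recovers the secret
with all but negligible probability.
\end{theorem}

The adversary of \cite{kkpw} is computationally unbounded. It decrypts the garbled circuit, reads off a pebbling
configuration, and checks it on a random input. For Theorem \ref{main} the ability to look inside a garbled circuit
has to be given to everyone, without harming CPA security. We publish an obfuscated \textit{tester} which holds a
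trapdoor for all keys and which answers only when the input is a hash of the garbled circuit. This outline is due to
Hofheinz, Rao and Wichs \cite{hrw}, who used it to separate standard security from security under selective opening.

The main point is the design of the tester. We show that its output does not change when its trapdoor is disabled for
any one key, unless the hash takes a single, efficiently computable value. If the tester needs a particular key, then
there is a path through the circuit along which, without that key, every wire has at most one usable key left. The
values of these wires are therefore fixed by the garbled circuit, and our circuit is built so that the values along
any path determine the hash. The hash function of Peikert and Shiehian \cite{ps} can be made to avoid this value on
every input, after which indistinguishability obfuscation lets us remove the challenge key from the tester.

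Three further ideas come from earlier work. A network of XOR gates monitored by AND gates is used in \cite{kkpw}.
Looking at the last open path to the top of a graph goes back to Cook's pebbling bound for pyramids \cite{cook}. The
way we embed and puncture the trapdoor follows Sahai and Waters \cite{sw}.

\section{A tester which does not depend on any one key}\label{tester}

This section contains no computational assumptions. Subsections \ref{tagged} and \ref{triangle} describe the
encryption schemes and the graph on which the tester works. Subsection \ref{deftester} defines the tester and
Subsection \ref{removing} proves its invariance.

\subsection{Tagged encryption schemes}\label{tagged}

\begin{definition}\label{taggeddef}
A tagged scheme is given by a key sampler, a perfectly correct base encryption scheme $(E,D)$ with deterministic
decryption, and deterministic maps $\name$, $\secr$, $\tg$, $\inv$ with fixed output lengths such that, for all keys
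$r,r'$,
\begin{enumerate}
\item if $\name(r)=\name(r')$ then $\secr(r)=\secr(r')$,
\item $\tg(r)$ begins with $\name(r)$, and
\item $\inv(\tg(r))=\secr(r)$.
\end{enumerate}
The base scheme need not reject wrong keys. We call any string $t$ of the same length as $\tg(r)$ a tag, and we call
the corresponding prefix of $t$ its name. The trapdoor map $\inv$ is defined on all tags.
\end{definition}

\begin{definition}
A handle is a pair $k=(a,\kappa)$ consisting of a name and a key of the base scheme. The handle of a key $r$ is
$\langle r\rangle=(\name(r),\secr(r))$. We set $\dec((a,\kappa),(t,e))=D_\kappa(e)$ if $t$ has name $a$, and $\bot$
otherwise. Encryption and decryption in the tagged scheme are
$$\Enc_r(M)=(\tg(r),E_{\secr(r)}(M)),\qquad \Dec_r(t,e)=\dec(\langle r\rangle,(t,e)).$$
\end{definition}

Note that $\dec$ uses neither $\tg$ nor $\inv$, and that a key with the wrong name is always rejected.

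\subsection{The triangle}\label{triangle}

\begin{definition}
Fix $\ell\geq1$ and let $m=\ell+2$. The triangle has vertex set $W=\{(i,j):0\leq i<j\leq m\}$.
\begin{enumerate}
\item The vertex $(i,j)$ lies in layer $i$. The vertices in layer $0$ are the sources.
\item For $i\geq1$, the left parent of $(i,j)$ is $(i-1,j)$ and its right parent is $(i-1,i)$.
\item The top is $T=(\ell+1,\ell+2)$.
\end{enumerate}
For $x\in\bits^m$, put $x_0=0$ and $y_{(i,j)}(x)=x_i\oplus x_j$.
\end{definition}

\begin{proposition}\label{xor}
If $w$ has parents $u$ and $v$ then $y_w(x)=y_u(x)\oplus y_v(x)$.
\end{proposition}
\begin{proof}
We have $(x_{i-1}\oplus x_j)\oplus(x_{i-1}\oplus x_i)=x_i\oplus x_j$.
\end{proof}

\begin{proposition}\label{unique}
For each $i\in[\ell]$, let $w_i$ be a vertex in layer $i$ and let $v_i$ be a bit. There is exactly one
$h\in\bits^\ell$ such that $y_{w_i}(h,0,0)=v_i$ for all $i\in[\ell]$, and it can be found efficiently.
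\end{proposition}
\begin{proof}
Write $w_i=(i,j_i)$, where $j_i>i$. The conditions on $x=(h,0,0)$ are $x_i=v_i\oplus x_{j_i}$. They determine
$x_\ell,x_{\ell-1},\dots,x_1$ in this order.
\end{proof}

\subsection{Defining the tester}\label{deftester}

The same tester will serve for garbling and for secret sharing. We collect the parts which depend on the application
in a reader.

\begin{definition}
A record is a string $X$ of a fixed length $N$ which lists two tags for each $w\in W$, followed by other data. A
reader consists of three deterministic procedures which may use $\name$, $\secr$ and $\dec$, but not $\tg$ or $\inv$.
\begin{enumerate}
\item $\Next(X,w,k,k')$ takes a vertex $w$ which is not a source and two handles. It returns a string or $\bot$.
\item $\Val(X,w,k,S)$ takes a vertex $w$ in one of the layers $1,\dots,\ell$, a handle $k$ and a set $S$ of two
handles. It always returns a bit.
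\item $\Out(X,z,S)$ takes an auxiliary string $z$ of fixed length and a set $S$ of two handles. It returns a string.
\end{enumerate}
If $\Next(X,w,k,k')$ is a key $r$ whose name is the name of one of the two tags listed for $w$, we set
$\step(X,w,k,k')=\langle r\rangle$. Otherwise we set $\step(X,w,k,k')=\bot$.
\end{definition}

\begin{definition}
Suppose that we have a record $X$ and a set $L_u$ of at most two handles for each source $u$. The closure of these
sets assigns to each vertex $w$ with left parent $u$ and right parent $v$ the set
$$L_w=\{\step(X,w,k,k'):k\in L_u,\ k'\in L_v\}\setminus\{\bot\}.$$
\end{definition}

\begin{proposition}\label{closure}
In a closure, $|L_w|\leq2$ for all $w$. If $L'$ is another closure for the same record and $L'_u\subseteq L_u$ for all
sources $u$, then $L'_w\subseteq L_w$ for all $w$.
\end{proposition}
\begin{proof}
If $w$ is not a source, each element of $L_w$ is the handle of a key with one of two given names. By condition 1 of
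Definition \ref{taggeddef}, the name of a key determines its handle. The second statement follows by induction on the
layer.
\end{proof}

\begin{definition}\label{testdef}
Fix a tagged scheme, a reader and a function $H:\bits^N\to\bits^\ell$. On input a record $X$, keys $r_1,\dots,r_m$ and
a string $z$, the procedure $\Test$ does the following.
\begin{enumerate}
\item For each source $u$, let $L_u$ consist of the handles $(\text{name of }t,\ \inv(t))$ for the two tags $t$ listed
for $u$. Compute the closure. Reject unless $|L_T|=2$.
\item Set $k_{(0,j)}=\langle r_j\rangle$ for $j\in[m]$, and reject unless $k_u\in L_u$ for every source $u$. Layer by
layer, set $k_w=\step(X,w,k_u,k_v)$, where $u,v$ are the left and right parents of $w$. Reject if any $k_w$ is $\bot$.
\item Let $x=(H(X),0,0)$. Reject unless $\Val(X,w,k_w,L_T)=y_w(x)$ for every $w$ in layers $1,\dots,\ell$.
\item Return $\Out(X,z,L_T)$.
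\end{enumerate}
\end{definition}

\begin{definition}\label{honestdef}
Let $r_w^b$, for $w\in W$ and $b\in\bits$, be keys with distinct names, and let
$S=\{\langle r_T^0\rangle,\langle r_T^1\rangle\}$. A record $X$ is honest for these keys if, for all bits $b,c$,
\begin{enumerate}
\item the tags listed for each $w$ are $\tg(r_w^0)$ and $\tg(r_w^1)$, in some order,
\item $\Next(X,w,\langle r_u^b\rangle,\langle r_v^c\rangle)=r_w^{b\oplus c}$ whenever $w$ has left parent $u$ and
right parent $v$, and
\item $\Val(X,w,\langle r_w^b\rangle,S)=b$ for every $w$ in layers $1,\dots,\ell$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{accepts}
Let $X$ be honest, let $x=(H(X),0,0)$, and let $r_j=r_{(0,j)}^{x_j}$. Then $\Test(X,r_1,\dots,r_m,z)=\Out(X,z,S)$.
\end{proposition}
\begin{proof}
Conditions 1 and 2 give $L_w=\{\langle r_w^0\rangle,\langle r_w^1\rangle\}$ by induction on the layer, so $L_T=S$.
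Together with Proposition \ref{xor} they also give $k_w=\langle r_w^{y_w(x)}\rangle$. Step 3 then passes by
condition 3.
\end{proof}

\subsection{Removing one key}\label{removing}

\begin{definition}
For a name $a$, the procedure $\Test^a$ is $\Test$ with one change. If none of $r_1,\dots,r_m$ has name $a$, then the
tags with name $a$ are skipped when the sets at the sources are formed in step 1.
\end{definition}

So $\Test^a$ applies the trapdoor to a tag with name $a$ only when it has been given a key with that name. The next
lemma holds for all records, honest or not.

\begin{lemma}\label{invariance}
For each name $a$ there is a function $f_a:\bits^N\to\bits^\ell$ such that
\begin{enumerate}
\item $f_a$ does not depend on $H$, and it can be computed in polynomial time given $a$ and access to the reader and
to the maps of the tagged scheme, including $\inv$, and
\item if $H(X)\neq f_a(X)$, then $\Test$ and $\Test^a$ agree on all inputs with record $X$.
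\end{enumerate}
\end{lemma}
\begin{proof}
Given $X$, let $L$ be the closure from step 1 of $\Test$, and let $L'$ be the closure obtained when the tags with name
$a$ are skipped at the sources. Neither depends on $H$ or on the other inputs. By Proposition \ref{closure},
$L'_w\subseteq L_w$ and $|L_w|\leq2$ for all $w$. Call $w$ \textit{deficient} if $L'_w\neq L_w$. A deficient vertex
has $|L'_w|\leq1$. A deficient vertex which is not a source has a deficient parent, since the set at a vertex is
determined by $X$ and the sets at its parents.

We now define $f_a(X)$. Suppose that $|L_T|=2$ and that $T$ is deficient. Starting at $T$, move repeatedly to a
deficient parent, preferring the left one. This gives a deficient vertex $w_i$ in each layer $i\in[\ell]$. Suppose
also that each $L'_{w_i}$ is nonempty, and let $k_i$ be its only element. Using Proposition \ref{unique}, let $f_a(X)$
be the unique $h$ with
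\begin{equation}\label{badvalue}
y_{w_i}(h,0,0)=\Val(X,w_i,k_i,L_T)\qquad\text{for all }i\in[\ell].
\end{equation}
If any of these suppositions fails, let $f_a(X)=0^\ell$. This proves statement 1.

For statement 2, fix an input $(X,r_1,\dots,r_m,z)$ with $H(X)\neq f_a(X)$. If some $r_j$ has name $a$, the two
procedures are the same. Otherwise $\Test$ works with $L$ and $\Test^a$ works with $L'$. At a source $u$, all handles
in $L_u\setminus L'_u$ have name $a$, so $k_u\in L_u$ if and only if $k_u\in L'_u$. The rest of step 2 does not refer
to the closure. Hence the conditions of step 2 fail for both procedures or hold for both, with the same handles $k_w$.
If they fail, both reject. So assume that they hold. By induction on the layer, $k_w\in L'_w$ for all $w$. There are
two cases.
\begin{enumerate}
\item If $T$ is not deficient then $L'_T=L_T$. The check in step 1 and all of steps 3 and 4 use the closure only
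through this set, so the outputs agree.
\item If $T$ is deficient then $|L'_T|\leq1$, so $\Test^a$ rejects. Suppose that $\Test$ reaches step 4. Then
$|L_T|=2$, so the vertices $w_i$ are defined. Since $k_{w_i}\in L'_{w_i}$, these sets are nonempty and $k_i=k_{w_i}$.
Step 3 now says that $h=H(X)$ satisfies \eqref{badvalue}. This gives $H(X)=f_a(X)$, a contradiction. So $\Test$
rejects as well.\qedhere
\end{enumerate}
\end{proof}

\section{Attacks from the tester}\label{attacks}

In this section we show that one evaluation of $H$ and one evaluation of $\Test$ are enough to break each of Yao's two
constructions. Both attacks work for every tagged scheme and every $H$.

\subsection{Garbled circuits}\label{garblingattack}

\begin{definition}
The circuit $C_\ell$ has inputs $x\in\bits^m$ and $s\in\bits^\ell$. Its wires are as follows.
\begin{enumerate}
\item The source $(0,j)$ is the input wire $x_j$. Every other $w\in W$ is the XOR of its left and right parents.
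\item For each $w\in(W\setminus\{T\})\cup\{s_1,\dots,s_\ell\}$ there is an AND gate $A_w$ with left input $w$ and
right input $T$. There is also an AND gate $A_T$ with left input $T$ and right input $(0,1)$.
\item The output is the OR of all the AND gates, computed by a balanced binary tree.
\end{enumerate}
\end{definition}

This circuit has size $O(\ell^2)$ and depth $\ell+O(\log\ell)$. By Proposition \ref{xor}, each $w\in W$ carries the
value $y_w(x)$. If $x$ ends in two zeros then $T$ carries $0$, so $C_\ell(x,s)=0$ for every $s$. On such inputs a
secure garbling must hide $s$ completely.

The gate $A_w$ lets anyone who holds both keys of $T$ find out what a key of $w$ stands for. With the key for $0$, the
two keys of $T$ lead to the same key of $A_w$. With the key for $1$, they lead to different keys.

\begin{definition}
A garbling record lists two tags for each $w\in W$ and a table $\tau_g$ for each gate $g$ of $C_\ell$. For a table
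$\tau$ and handles $k,k'$, let $\opn(\tau,k,k')$ be the first value of $\dec(k',\dec(k,e))$ other than $\bot$ as $e$
runs through the rows of $\tau$, or $\bot$ if there is none. The garbling reader is as follows.
\begin{enumerate}
\item $\Next(X,w,k,k')=\opn(\tau_w,k,k')$.
\item $\Val(X,w,k,\{k',k''\})$ is $0$ if $\opn(\tau_{A_w},k,k')=\opn(\tau_{A_w},k,k'')$ and $1$ otherwise. We use the
same formula when $w$ is one of the wires $s_i$.
\item For a list of keys $z=(z_1,\dots,z_\ell)$, the $i$th bit of $\Out(X,z,S)$ is
$\Val(X,s_i,\langle z_i\rangle,S)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{garblinglemma}
Suppose that the keys sampled in a garbling of $C_\ell$ have distinct names. From the garbled circuit and one
evaluation of $H$, one can efficiently compute a string $x$ such that $C_\ell(x,s)=0$ for all $s$. Given the garbled
input for $(x,s)$, one evaluation of $\Test$ then recovers $s$.
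\end{lemma}
\begin{proof}
Each $w\in W$ is the left input of $A_w$, so the two tags of $w$ appear in the clear in the rows of $\tau_{A_w}$. Form
the record $X$ from these tags and the tables, and let $x=(H(X),0,0)$.

Consider a gate $w$ with operation $g$, left input $u$ and right input $v$. Since the names are distinct, exactly one
row of $\tau_w$ passes both name checks for the handles $\langle r_u^b\rangle$ and $\langle r_v^c\rangle$. So
$$\opn(\tau_w,\langle r_u^b\rangle,\langle r_v^c\rangle)=r_w^{g(b,c)}.$$
Applied to the XOR gates, this gives condition 2 of Definition \ref{honestdef}. Applied to $A_w$ for $w\neq T$, it
shows that $\Val(X,w,\langle r_w^b\rangle,S)$ compares $r_{A_w}^0$ with $r_{A_w}^b$ and therefore equals $b$. Hence
$X$ is honest.

Now run $\Test$ on $X$ and the keys for $x$, taking $z$ to be the keys for $s$. By Proposition \ref{accepts} it
returns $\Out(X,z,S)$, which is $s$ by the same calculation of $\Val$.
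\end{proof}

In particular, the adversary which chooses the inputs $(x,0^\ell)$ and $(x,1^\ell)$ wins the adaptive game whenever
the names are distinct.

\subsection{Secret sharing}\label{sharingattack}

\begin{definition}[\cite{vinod}, \cite{jkkkpw}]
Consider a monotone circuit with one input wire for each party, built from AND and OR gates with two incoming wires
and one outgoing wire, and from fan-out gates with one incoming wire. Yao's secret sharing scheme labels the output
wire with the secret, which has the length of a key, and labels the other wires from the output down.
\begin{enumerate}
\item Both incoming wires of an OR gate get the label of its outgoing wire.
\item The incoming wires of an AND gate get random labels whose XOR is the label of its outgoing wire.
\item The incoming wire of a fan-out gate gets a fresh key $r$, and the label of each outgoing wire is encrypted under
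$r$.
\end{enumerate}
The share of a party consists of the label of its input wire and all the ciphertexts. An adaptive adversary asks for
shares one at a time, and the set of parties it corrupts must not satisfy the circuit.
\end{definition}

\begin{definition}
The monotone circuit $C_\ell^+$ has parties $P_j^b$ for $j\in[m]$ and $b\in\bits$, and fan-out gates $G_w^b$ for
$w\in W$ and $b\in\bits$. The gate $G_{(0,j)}^b$ is fed by $P_j^b$. If $w$ has left parent $u$ and right parent $v$,
then $G_w^b$ is fed by
$$(G_u^0\wedge G_v^b)\vee(G_u^1\wedge G_v^{1\oplus b}).$$
The output is $(G_T^0\vee G_T^0)\wedge(G_T^1\vee G_T^1)$.
\end{definition}

The repetitions in the output only serve to give $G_T^0$ and $G_T^1$ two outgoing wires each. The circuit has size
$O(\ell^2)$ and depth $O(\ell)$. Let $r_w^b$ be the key of $G_w^b$. If $w$ has parents $u,v$, then the AND gate
$G_u^b\wedge G_v^c$ belonging to $w$ gives rise to two ciphertexts, one under $r_u^b$ and one under $r_v^c$. The XOR
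of their plaintexts is $r_w^{b\oplus c}$.

\begin{definition}
A sharing record lists two tags $t_w^0,t_w^1$ for each $w\in W$, in this order, and a ciphertext for each outgoing
wire of a fan-out gate. The index of a handle $k$ at $w$ is $1$ if $k$ has the same name as $t_w^1$, and $0$
otherwise. The sharing reader is as follows.
\begin{enumerate}
\item To compute $\Next(X,w,k,k')$, let $b$ and $c$ be the indices of $k$ and $k'$ at the left parent $u$ and the
right parent $v$. Decrypt the two ciphertexts of the gate $G_u^b\wedge G_v^c$ belonging to $w$ with $k$ and $k'$, and
return the XOR of the results.
\item $\Val(X,w,k,S)$ is the index of $k$ at $w$.
\item $\Out(X,z,S)=S$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{sharinglemma}
Suppose that the keys sampled in a sharing for $C_\ell^+$ have distinct names. With one evaluation of $H$ and one of
$\Test$, an efficient adaptive adversary recovers the secret from the shares of an unauthorized set.
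\end{lemma}
\begin{proof}
The adversary first corrupts $P_m^0$ and so obtains all the ciphertexts. It reads $t_w^b=\tg(r_w^b)$ from a ciphertext
of $G_w^b$ and forms the record $X$. This record is honest by the description of the ciphertexts above. The adversary
computes $x=(H(X),0,0)$ and corrupts $P_j^{x_j}$ for every $j<m$.

The corrupted set is $\{P_j^{x_j}:j\in[m]\}$. By induction on the layer, it satisfies $G_w^b$ if and only if
$b=y_w(x)$. It does not satisfy $G_T^1$, so it is unauthorized. Its shares contain the keys $r_{(0,j)}^{x_j}$, so by
Proposition \ref{accepts}, $\Test$ returns $\langle r_T^0\rangle$ and $\langle r_T^1\rangle$. These handles decrypt
the labels of the two wires entering the output gate, and the XOR of these labels is the secret.
\end{proof}

\section{A counterexample in the standard model}\label{standard}

We now construct a tagged scheme which stays CPA-secure when $H$ and $\Test$ are made public. Subsection \ref{tools}
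lists the tools, Subsection \ref{construction} gives the scheme, and Subsection \ref{security} proves its security.
Throughout, $\ell=\lceil\lambda^\varepsilon\rceil$ and the reader is either of the two from Section \ref{attacks}.

\subsection{Tools}\label{tools}

An indistinguishability obfuscator \cite{bgi} is an efficient randomized map $\iO$ from circuits to circuits computing
the same function, such that the obfuscations of any two equivalent circuits of equal size are computationally
indistinguishable. See \cite{jls} for a construction from well-studied assumptions.

The following three objects exist if one-way functions do, and hence under LWE.
\begin{enumerate}
\item A perfectly correct CPA-secure base scheme $(E,D)$ with uniform keys in $\bits^\lambda$, deterministic
decryption, and ciphertext length determined by the message length \cite{ggm}.
\item A commitment $\Com_\sigma(\kappa;\rho)$ to strings $\kappa\in\bits^\lambda$, with coins $\rho$ and a public
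random string $\sigma$ \cite{naor}. All but a negligible fraction of the strings $\sigma$ are \textit{binding},
meaning that $\Com_\sigma(\kappa;\rho)=\Com_\sigma(\kappa';\rho')$ implies $\kappa=\kappa'$. Commitments to any two
strings are computationally indistinguishable.
\item A puncturable pseudorandom function $F_K$ from commitments to $\bits^\lambda$ (see \cite{sw}). For each point
$a$ there is a punctured key $K\{a\}$ which evaluates $F_K$ at all other points. If $a$ is chosen independently of
$K$, then $F_K(a)$ is pseudorandom given $K\{a\}$.
\end{enumerate}

We also need a somewhere statistically correlation intractable hash family. This notion is due to Canetti et al.\
\cite{cchlrrw}.

\begin{theorem}[Peikert and Shiehian \cite{ps}]\label{hash}
Assume LWE. For every constant $\varepsilon>0$ and all polynomially bounded $N$ and $B$, there is an efficiently
computable family $H_\hk:\bits^N\to\bits^\ell$, where $\ell=\lceil\lambda^\varepsilon\rceil$, with efficient key
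samplers $\HGen$ and $\StatGen$ such that for every sequence of circuits $f:\bits^N\to\bits^\ell$ of size at most $B$,
\begin{enumerate}
\item the keys produced by $\HGen(1^\lambda)$ and $\StatGen(1^\lambda,f)$ are computationally indistinguishable, and
\item with all but negligible probability over $\hk\leftarrow\StatGen(1^\lambda,f)$, we have $H_\hk(X)\neq f(X)$ for
every $X\in\bits^N$.
\end{enumerate}
\end{theorem}

To obtain this output length, run the construction of \cite{ps} with a small enough power of $\lambda$ as its security
parameter, pad its output with zeros, and apply $\StatGen$ to the corresponding prefix of the output of $f$.

\subsection{Constructing the scheme}\label{construction}

\begin{definition}\label{scheme}
The setup algorithm samples $\sigma$, $K$ and $\hk\leftarrow\HGen(1^\lambda)$. A key is a uniformly random pair
$r=(\kappa,\rho)$. We define
\begin{align*}
\name(r)&=\Com_\sigma(\kappa;\rho), & \secr(r)&=\kappa,\\
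\tg(r)&=(\name(r),F_K(\name(r))\oplus\kappa), & \inv(a,c)&=F_K(a)\oplus c.
\end{align*}
Let $\Test$ be the tester for these maps and $H=H_\hk$. The public parameters are
$$(\sigma,\ \hk,\ \iO(\tg),\ \iO(\Test)).$$
Encryption and decryption are as in Subsection \ref{tagged}, with $\tg$ evaluated by its obfuscation.
\end{definition}

If $\sigma$ is binding, this is a tagged scheme. For the negligible fraction of other $\sigma$, we truncate each set
in a closure to its first two elements, so that all circuits have a fixed polynomial size. When $\sigma$ is binding,
two independent keys have the same name with probability at most $2^{-\lambda}$, so wrong keys are rejected as
required.

The parameters can be chosen without circularity. Keys and ciphertexts contain neither $\hk$ nor an obfuscated program,
so the record length $N$ is a polynomial in $\lambda$ which can be fixed first. By statement 1 of Lemma
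\ref{invariance}, the functions $f_a$, with $\sigma$, $K$ and $a$ built in, have circuits of a polynomial size $B$
which does not depend on the hash family. We take the hash family for this $N$ and $B$. Finally, before obfuscating we
pad $\tg$, $\Test$ and their replacements in the proof below to a common size.

\subsection{Proving CPA security}\label{security}

\begin{lemma}\label{cpa}
The scheme of Definition \ref{scheme} is CPA-secure.
\end{lemma}
\begin{proof}
We go through a sequence of games and show that the probability of guessing $b$ changes negligibly at each step.

\medskip\noindent\textbf{Game 0.} This is the CPA game. The challenge key $r^*=(\kappa^*,\rho^*)$ is independent of
the public parameters, so we may sample it before $\hk$. Write $a^*=\name(r^*)$ and $t^*=\tg(r^*)=(a^*,c^*)$, where
$c^*=F_K(a^*)\oplus\kappa^*$. In this game and all later ones, a query $(M_0,M_1)$ is answered by
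$(t^*,E_{\kappa^*}(M_b))$.

\medskip\noindent\textbf{Game 1.} We sample $\hk\leftarrow\StatGen(1^\lambda,f_{a^*})$. Once $\sigma$, $K$ and $r^*$
are fixed, $f_{a^*}$ is a fixed circuit of size at most $B$, and the rest of the game can be run efficiently given
$\hk$. So statement 1 of Theorem \ref{hash} applies.

\medskip\noindent\textbf{Game 2.} In place of $\tg$ and $\Test$ we obfuscate the following circuits. They contain only
$\sigma$, $\hk$, $t^*$ and the punctured key $K\{a^*\}$.
\begin{enumerate}
\item The first circuit returns $t^*$ on keys with name $a^*$. On other keys it computes $\tg$ using $K\{a^*\}$.
\item The second circuit runs $\Test^{a^*}$. It uses $K\{a^*\}$ to evaluate $\inv$ on tags whose name is not $a^*$. It
needs $\inv$ on a tag with name $a^*$ only if one of its inputs $r_j=(\kappa,\rho)$ has name $a^*$. In that case it
uses $c^*\oplus\kappa$ in place of $F_K(a^*)$.
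\end{enumerate}
With all but negligible probability, $\sigma$ is binding and $H_\hk(X)\neq f_{a^*}(X)$ for all $X$. Assume that both
hold. Every key $(\kappa,\rho)$ with name $a^*$ then has $\kappa=\kappa^*$. So the first circuit computes exactly $\tg$
and the second computes exactly $\Test^{a^*}$. By Lemma \ref{invariance}, $\Test^{a^*}$ and $\Test$ agree on every
input. Two applications of the security of $\iO$ show that Games 1 and 2 are indistinguishable.

\medskip\noindent\textbf{Game 3.} We go back to $\hk\leftarrow\HGen(1^\lambda)$ and keep the new circuits. This is
indistinguishable from Game 2 for the reason given in Game 1.

\medskip\noindent\textbf{Game 4.} We replace $c^*$ by a uniform string. Game 3 uses $K$ only through $K\{a^*\}$ and
$c^*=F_K(a^*)\oplus\kappa^*$, and $a^*$ is independent of $K$. So the security of the puncturable function applies.

\medskip\noindent\textbf{Game 5.} We replace $a^*$ by $\Com_\sigma(0^\lambda;\rho^*)$. Game 4 uses $\rho^*$ only to
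compute $a^*$, so the hiding property of the commitment applies.

\medskip
In Game 5, the uniform string $\kappa^*$ is used only as the key of $E$ in the answers to queries. By the CPA security
of the base scheme, the advantage in this game is negligible.
\end{proof}

\begin{remark}
Suppose that $\Dec_r$ is changed to reject unless the whole tag equals $\tg(r)$. Decryption queries can then be
answered from $t^*$ and a decryption oracle for $\kappa^*$. The same games show that the scheme is CCA-secure if the
base scheme is. The attacks are unaffected, so CCA security does not imply adaptive security either.
\end{remark}

\subsection{Putting everything together}

\noindent{\bf Theorem \ref{main}.}
{\it Assume LWE and indistinguishability obfuscation for circuits. For every constant $\varepsilon>0$ there is a
CPA-secure encryption scheme for which an efficient adversary wins the adaptive game on
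$C_{\lceil\lambda^\varepsilon\rceil}$ with all but negligible probability.}

\begin{proof}
Take the scheme of Definition \ref{scheme} with the garbling reader. It is CPA-secure by Lemma \ref{cpa}. The garbling
samples $O(\ell^2)$ keys. Except with negligible probability, $\sigma$ is binding and the first components of these
keys are distinct, so their names are distinct. The adversary can evaluate $H_\hk$ and $\Test$ from the public
parameters. It wins by Lemma \ref{garblinglemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharing}]
Use the same argument with the sharing reader, the circuit $C_\ell^+$ and Lemma \ref{sharinglemma}.
\end{proof}

\section{A tight black-box lower bound}\label{oracle}

In Section \ref{standard} the depth was $\lambda^\varepsilon$ only because of the output length of the hash function.
In this section we replace the hash function and the obfuscation by oracles, which allows much smaller $\ell$.

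\subsection{The oracle}

\begin{definition}
Let $\pi$ be a random permutation of $\bits^\lambda$ and let $H:\bits^N\to\bits^\ell$ be a random function. For
$r,\nu\in\bits^\lambda$ and $n\geq1$, let $R(r,\nu,n)$ be a random string of $n$ bits. All of these are independent.
Keys are uniform strings $r\in\bits^\lambda$, and
$$\name(r)=\tg(r)=\pi(r),\qquad\secr(r)=r,\qquad\inv=\pi^{-1},\qquad E_r(M)=(\nu,M\oplus R(r,\nu,|M|)),$$
where $\nu$ is fresh and uniform. The oracle $\mathcal O$ answers queries to $\pi$, $R$, $H$ and $\Test$, where
$\Test$ uses the garbling reader.
\end{definition}

For every choice of $\mathcal O$ this is a tagged scheme. It has no public parameters.

\begin{lemma}\label{oraclecpa}
Let $\lambda\geq2\ell$. An algorithm which makes at most $q$ queries in total to $\mathcal O$ and the CPA challenger
has advantage $O(q2^{-\ell})$, on average over $\mathcal O$.
\end{lemma}
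\begin{proof}
We may assume that $q\leq2^\ell$. Let $r^*$ be the challenge key, and give $a^*=\pi(r^*)$ to the algorithm for free.

First replace $\Test$ by $\Test^{a^*}$. Fix $\pi$, $R$, $r^*$ and all coins, which fixes $f_{a^*}$, and sample the
values of $H$ when they are first needed. Each query involves $H$ at no more than one record $X$, and each new record
has $H(X)=f_{a^*}(X)$ with probability $2^{-\ell}$. If this never happens, then by Lemma \ref{invariance} no answer
changes. So the replacement changes the success probability by at most $q2^{-\ell}$.

The algorithm can evaluate $\Test^{a^*}$ by itself with $O(\ell^2)$ queries to $\pi$, $R$, $H$ and to $\pi^{-1}$ at
points other than $a^*$. Indeed, $\pi^{-1}(a^*)$ is needed only when it is one of the supplied keys. So we may consider
an algorithm which makes $Q=O(q\ell^2)$ queries of these four kinds. If $Q>2^{\lambda-1}$ then $q2^{-\ell}=\Omega(1)$
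and there is nothing to prove, so assume that $Q\leq2^{\lambda-1}$.

Next, answer each CPA query with $a^*$, a fresh nonce and a uniform string of the right length. The resulting game is
independent of $b$. It can be coupled with the previous game so that they agree until the challenger repeats a nonce
or the algorithm queries $\pi$ or $R$ with first argument $r^*$. A nonce repeats with probability at most
$q^22^{-\lambda}$. In the new game, as long as $r^*$ has not been queried, it is uniformly distributed over the strings
which have been neither the first argument of a query to $\pi$ or $R$ nor an answer of $\pi^{-1}$. There are at least
$2^\lambda-Q$ such strings, so $r^*$ is queried with probability at most $2Q2^{-\lambda}$.

The advantage is therefore at most $q2^{-\ell}+(q^2+2Q)2^{-\lambda}$. Since $q\leq2^\ell$ and $\lambda\geq2\ell$, this
is $O(q2^{-\ell})$.
\end{proof}

\subsection{Bounding the loss}

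\noindent{\bf Theorem \ref{tight}.}
{\it For all sufficiently large $\ell$ and all $\lambda\geq2\ell$, every black-box reduction for $C_\ell$ has loss
$\Omega(2^\ell)$. In terms of the depth $\delta$ of $C_\ell$, the loss is at least $2^{\delta-O(\log\delta)}$.}

\begin{proof}
For every fixed $\mathcal O$, the $O(\ell^2)$ keys of a garbling have distinct names except with probability
$O(\ell^42^{-\lambda})$. So for large $\ell$ the adversary from Lemma \ref{garblinglemma} wins with probability at
least $\frac9{10}$ for every $\mathcal O$. A $(q,\eta)$ black-box reduction, run with this scheme and this adversary,
then has advantage at least $\eta$ for every $\mathcal O$, and hence on average.

Each call to the scheme or to the adversary's next-message function can be answered with $O(1)$ queries to
$\mathcal O$. Lemma \ref{oraclecpa} gives $\eta=O(q2^{-\ell})$, so $q/\eta=\Omega(2^\ell)$. The last statement follows
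from $\delta=\ell+O(\log\ell)$.
\end{proof}

\begin{remark}
With the sharing reader and Lemma \ref{sharinglemma}, the same proof shows that black-box reductions for Yao's secret
sharing scheme on $C_\ell^+$ have loss $\Omega(2^\ell)$, which is exponential in the depth.
\end{remark}

\section{Conclusion}\label{conclusion}

Under LWE and indistinguishability obfuscation, CPA security does not imply adaptive security for either of Yao's
constructions. For garbling, logarithmic depth is exactly the limit of black-box reductions with polynomial loss. A
proof of adaptive security for all circuits must therefore use a further property of the encryption scheme or change
the construction, as in \cite{hjosw}.

Our scheme is designed to fail, and we do not obtain an attack on the instantiations used in practice. Several
questions remain. The scheme of Section \ref{standard} uses public parameters to give all keys a common trapdoor, and
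we do not know a counterexample in the standard model without them. We also do not know whether obfuscation can be
avoided, or whether there is a counterexample in the standard model at every depth $\omega(\log\lambda)$.

\end{document}
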